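\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\big[\!\big[ #1\big]\!\big]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Kac's Program from Arbitrary Chaotic Data]{Kac's Program for the Landau--Coulomb Equation from Arbitrary Chaotic Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

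\begin{document}

\begin{abstract}
We prove propagation of chaos for Kac's conservative particle system with Coulomb interactions in the sense in which Kac defined it. The initial laws are only assumed to be chaotic, with a bounded sixth moment and a bounded limit density. No entropy, Fisher information or independence assumption is made on them, and the initial velocities may be deterministic. The empirical measure converges to the solution of the homogeneous Landau equation uniformly in time, the marginals converge in total variation at every positive time, and the system relaxes to equilibrium on a time scale independent of the number of particles. The main tool is an interior estimate for the master equation: from any exchangeable initial law, the Fisher information per particle on nondegenerate configurations is $O(1/t)$, uniformly in $N$. We combine it with a uniqueness theorem for solutions of the Landau equation that attain their initial datum only weakly.
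\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Landau equation is the basic collisional model of plasma physics. Its derivation from Newton's laws is open. Kac \cite{Kac} proposed to derive spatially homogeneous kinetic equations from a conservative Markov process for $N$ velocities instead. He called a sequence of exchangeable laws \emph{$f_0$-chaotic} if its $k$-marginals converge weakly to $f_0^{\otimes k}$ for every $k$, and he asked that this property be propagated by the dynamics. Equivalently \cite{Szn}, whenever the empirical measure is close to $f_0$ at time $0$, it should be close to the solution $f_t$ at time $t$. This says that the macroscopic state determines the macroscopic evolution, however the particles were prepared.

For Coulomb interactions, the mean-field limit was first proved by Feng--Wang \cite{FW1} and Tabary \cite{Tab}, and Feng--Wang \cite{FW2} recently made it quantitative and uniform in time. These results concern well-prepared particles. The initial law is $f_0^{\otimes N}$ in \cite{FW1,FW2}, and \cite{Tab} rests on a bound for its Fisher information per particle. Kac's notion of chaos gives no such control. A chaotic law may be atomic, or its particles may be packed in clusters of arbitrarily high density, where the collision rate is arbitrarily large. It was not known whether such invisible structure can change the macroscopic evolution. We show that it cannot.

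\subsection{Landau Equation}

We consider, in $\R^3$,
\begin{equation}\label{landau}
\partial_tf=\nabla\cdot\big((a*f)\nabla f-(b*f)f\big),\qquad a(z)=\frac{|z|^2\operatorname{Id}-z\otimes z}{|z|^3},
\end{equation}
where $b=\nabla\cdot a=-2z/|z|^3$ and $\nabla\cdot b=-8\pi\delta_0$. Let $\jp v=(1+|v|^2)^{1/2}$. For a probability measure $g$ we write $M_m(g)=\int\jp v^m\ud g$, and $\Sigma(g)$ for its covariance matrix. Its entropy and Fisher information are $H(g)=\int g\log g$ and $I(g)=\int|\nabla g|^2/g$. For $(v,v_*)\in\R^6$ put
\[
z=v-v_*,\quad r=|z|,\quad X=z\times(\nabla_v-\nabla_{v_*}),\quad
\cA\varphi=\frac1{2r^3}\,X\cdot X\big(\varphi(v)+\varphi(v_*)\big).
\]
If $|\nabla^2\varphi|\le C\jp v^4$ and $\Phi=\varphi(v)+\varphi(v_*)$, then
\begin{equation}\label{Xphi}
|X\Phi|+|XX\Phi|\le Cr^2\max(\jp v,\jp{v_*})^4 ,
\end{equation}
where $XX\Phi$ is the matrix $(X^kX^l\Phi)_{k,l}$. Hence $\iint|\cA\varphi|\ud g\ud g_*\le C\cE(g)$, where
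\[
\cE(g)=\iint\frac{\jp v^4}{r}\ud g\ud g_*\in(0,\infty].
\]
A \emph{weak solution} on $[0,T]$ is a weakly continuous curve of probability measures with $\sup_tM_6(g_t)<\infty$ and $\int_0^T\cE(g_t)\ud t<\infty$ such that
\begin{equation}\label{weak}
\int\varphi\ud g_t=\int\varphi\ud g_0+\int_0^t\!\iint\cA\varphi\ud g_s\ud g_{s*}\ud s
\end{equation}
for all $\varphi\in C_c^\infty(\R^3)$. By dominated convergence, \eqref{weak} extends to all $\varphi\in C^2$ with $|\nabla^2\varphi|\le C\jp v^4$.

Throughout the article, $f_0$ is a probability density with
\begin{equation}\label{f0}
f_0\in L^\infty(\R^3),\qquad M_6(f_0)<\infty,\qquad \int vf_0=0,\qquad\int|v|^2f_0=3,
\end{equation}
and $\cM$ is the standard Gaussian density. We use the following known facts.

\begin{prop}\label{known}
There is a global weak solution $f$ with datum $f_0$ which is bounded on $[0,T]\times\R^3$ for every $T$. On any interval, two bounded weak solutions with the same datum coincide. Moreover,
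\[
M_6(f_t)\le C(1+t),\qquad \det\Sigma(f_t)\ge(2\pi e)^{-3}\|f_0\|_{L^\infty}^{-2}.
\]
\end{prop}

Uniqueness is due to Fournier \cite{Fou}. For existence, approximate $f_0$ by smooth compactly supported data and take the global solutions of Guillen--Silvestre \cite{GS}. They are uniformly bounded for a short time by the maximum principle. They satisfy $M_6\le C(1+t)$ by \cite[Lemma 8]{CDH}, and $I\le C_T(1+1/t)$ by \cite{Ji}. Sobolev's inequality and interpolation then bound $\jp v^{21/8}f_t$ in $L^{8/5}$ for $t>0$. This gives an $L^\infty$ bound by Silvestre's conditional estimate \cite{Sil}, in the form of \cite[Theorem 2.11]{Ji}. The bound on $\det\Sigma$ holds because $H(f_t)\le\log\|f_0\|_{L^\infty}$ and Gaussians minimize $H$ at given covariance.

\subsection{Particle System and Master Equation}

Let $N\ge4$ and $V=(v_1,\dots,v_N)$. We write $z_{ij}=v_i-v_j$, $r_{ij}=|z_{ij}|$, $X_{ij}=z_{ij}\times(\nabla_{v_i}-\nabla_{v_j})$ and $\mu_V=\frac1N\sum_i\delta_{v_i}$. Kac's particle system is
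\begin{equation}\label{SDE}
\ud v_i=-\frac4N\sum_{j\ne i}\alpha(r_{ij})z_{ij}\ud t+\sqrt{\frac2N}\sum_{j\ne i}\sqrt{\alpha(r_{ij})}\,\ud B^{ij}\times z_{ij},
\end{equation}
where the $B^{ij}=B^{ji}$, $i<j$, are independent Brownian motions in $\R^3$. The law $F_N$ of its solution $V_t$ solves the master equation
\begin{equation}\label{master}
\partial_tF_N=L_NF_N,\qquad L_N=\frac1N\sum_{i<j}\alpha(r_{ij})\,X_{ij}\cdot X_{ij}.
\end{equation}
For $\alpha(r)=r^{-3}$ this is the master equation of \cite{MPS,CG,FW1,FW2}.

We treat this kernel, labelled $\eps=0$, together with its regularizations. Fix a smooth convex function $\vartheta>0$ on $[0,\infty)$, constant near $0$ and equal to $s$ for $s\ge1$. For $\eps\in(0,1]$ let $\alpha(r)=(\eps\vartheta(r/\eps))^{-3}$. By convexity, $\vartheta(s)\ge s$ and $0\le s\vartheta'\le\vartheta$. Therefore
\begin{equation}\label{alpha}
(1+r)^{-3}\le\alpha\le r^{-3},\qquad r|\alpha'|\le3\alpha,\qquad\alpha(r)=r^{-3}\ \text{ for }r\ge\eps.
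\end{equation}
For $\eps>0$ the coefficients of \eqref{SDE} are smooth. For $\eps=0$, we show in Appendix \ref{app} that \eqref{SDE} has a unique global strong solution from every configuration of distinct points which are not all on one line. When $\eps=0$, the initial configuration is always assumed to be almost surely of this kind.

Momentum and energy are conserved, so $V_t$ stays on a sphere
\[
S=\Big\{V:\ \sum_iv_i=N\bar v,\quad\sum_i|v_i-\bar v|^2=3N\theta\Big\}.
\]
We call $S$ \emph{admissible} if $|\bar v|\le1$ and $\frac12\le\theta\le2$. We denote by $\sigma$ its uniform probability measure, and we write $\mu^N_t=\mu_{V_t}$.

\subsection{Main Results}

\begin{thm}[Propagation of Chaos]\label{main}
Let $f_0$ satisfy \eqref{f0}, and let $\eps_N\in[0,1]$ tend to $0$; the choice $\eps_N=0$ is allowed. Consider \eqref{SDE} with $\eps=\eps_N$ and with any initial data, random or deterministic, such that
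\begin{equation}\label{data}
\mu_0^N\to f_0\ \text{ weakly in probability},\qquad\sup_N\E M_6(\mu_0^N)<\infty.
\end{equation}
\begin{enumerate}
\item For every $T$, $\sup_{t\le T}W_2(\mu_t^N,f_t)\to0$ in probability. Moreover,
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\ \E\,W_2^2(\mu_t^N,f_t)=0 .
\]
\item If the initial laws are exchangeable, then for every $t>0$ and $k\ge1$ the $k$-marginals satisfy
\[
\lim_{N\to\infty}\|F_{N,k}(t)-f_t^{\otimes k}\|_{TV}=0 .
\]
\end{enumerate}
\end{thm}

For exchangeable laws, the first condition in \eqref{data} is exactly $f_0$-chaoticity. Part (2) can fail at $t=0$, where the marginals may be atomic. Strong chaos is thus generated by the dynamics.

Kac's second aim was to obtain relaxation to equilibrium from the particle system, at a speed independent of $N$. We prove this from individual configurations.

\begin{thm}[Relaxation]\label{relax}
In Theorem \ref{main}, assume that the initial configurations are deterministic, with $M_6(\mu_0^N)\le R_0$. There is $C=C(f_0,R_0)$ such that for all $T\ge1$,
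\[
\limsup_{N\to\infty}\ \sup_{t\ge T}\ \E\,W_2^2(\mu^N_t,\cM)\le CT^{-1/4}.
\]
\end{thm}

Both theorems rest on a regularization estimate for the master equation. For $R\ge1$ and $\delta\in(0,1]$ let
\[
\cG=\cG(R,\delta)=\{V\in S:\ M_6(\mu_V)\le R,\ \det\Sigma(\mu_V)\ge\delta\}.
\]

\begin{thm}[Generation of Fisher Information]\label{gen}
Let $N\ge4$, $\eps\in(0,1]$, and let $S$ be admissible. Let $F_N(0)$ be any exchangeable probability measure on $S$. For $t>0$, $F_N(t)$ has a smooth density with respect to $\sigma$ near $\cG$, and
\[
\frac1N\int_{\cG}\frac{|\nabla F_N(t)|^2}{F_N(t)}\ud\sigma\le C\Big(1+\frac1t\Big).
\]
Here $\nabla$ is the gradient on $S$, and $C$ depends only on $R$ and $\delta$.
\end{thm}

\begin{rmk}
Theorem \ref{main} gives no rate in $N$. As in \cite{FW1,FW2}, the limit datum $f_0$ is bounded, but we assume no smoothness, no finite Fisher information and no Gaussian bounds for it. We do not treat unbounded $f_0$.
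\end{rmk}

\subsection{Methodology}

The Fisher information decreases along \eqref{master} \cite{GS,CG}, but this is useless when it starts out infinite. We need a superlinear lower bound for its dissipation. Such a bound degenerates when the particles are nearly collinear or have large moments. These configurations have small probability, but they could carry most of the Fisher information.

We therefore localize in configuration space, with a cutoff $\chi$ depending on the empirical measure. A collision changes $\chi$ at rate $O(1/N)$, which compensates the factor $N$ in $|\nabla\log F_N|^2$. The worst error is cubic in $\nabla\log F_N$. The dissipation controls a quartic quantity, and this absorbs the error pointwise on the support of $\chi$. The result is a Riccati inequality $Y'\le-cY^2+C$ for the localized Fisher information per particle, with constants independent of $N$.

Limit points of the empirical measure then solve \eqref{landau}, but with $I(g_t)$ of size $1/t$ and with $g_t\to f_0$ only weakly. Such a solution could a priori receive mass concentration from infinitely small scales at $t=0$. To exclude this, we use the quartic dissipation to show that the Newtonian potential of $g_t$, smoothed at scale $\sqrt t$, stays bounded. This bounds the entropy, and a second application of the same estimate shows that no entropy is left above the level $\|f_0\|_{L^\infty}$ as $t\to0$. A maximum principle for the truncated entropy then shows that $g$ is bounded.

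\subsection{Related Literature}

For the Boltzmann equation with hard spheres or Maxwell molecules, Kac's program was carried out by Mischler--Mouhot \cite{MM}. For hard spheres, Norris \cite{Nor} proved estimates that hold from every initial configuration. For the Landau equation with Maxwellian molecules and hard potentials, see \cite{Car,FG,FLW}. With soft potentials, the singularity is usually controlled through the entropy or the Fisher information of the initial law, following Fournier--Hauray--Mischler \cite{FHM}; see \cite{FH} for the Landau equation and \cite{FM} for the Boltzmann equation. In the Coulomb case, convergence to the Landau hierarchy was proved in \cite{MPS,CG}, and propagation of chaos in \cite{FW1,Tab,FW2}, as discussed above.

Several ingredients come from earlier work. The Fisher information computation and the inequality on the sphere are due to Guillen--Silvestre \cite{GS}, and their $N$-particle form to Carrillo--Guo \cite{CG}. Tabary \cite{Tab} used the dissipation of the $N$-particle Fisher information in a tightness and uniqueness argument, and we follow that general scheme. For the Landau equation itself, instantaneous finiteness of the Fisher information was proved by Ji \cite{Ji} and Desvillettes--Golding--Gualdani--Loher \cite{DGGL}. Lemma \ref{alg} is a form of the coercivity estimate of Desvillettes--Villani \cite{DV}; see \cite{Rou,FW2} for related inequalities for particle systems. The truncated entropy was used for \eqref{landau} by Golse--Gualdani--Imbert--Vasseur \cite{GGIV}. That Fisher information bounds upgrade weak chaos is a theme of Hauray--Mischler \cite{HM}.

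\subsection{Structure of the Article}

Section \ref{sec2} proves Theorem \ref{gen}. Section \ref{sec3} contains the uniqueness theorem. Section \ref{sec4} proves the mean-field limit on bounded time intervals, and Section \ref{sec5} completes the proofs of Theorems \ref{main} and \ref{relax}. Appendix \ref{app} treats the system without cutoff.

\section{Generation of Fisher Information}\label{sec2}

In this section $\eps\in(0,1]$, the sphere $S$ is admissible, and $F=F_N$ is an exchangeable solution of \eqref{master} on $S$. Integrals are taken with respect to $\sigma$, and $\nabla$ is the gradient on $S$. Constants $C$ may depend on $R$ and $\delta$, but never on $N$, $\eps$, $t$ or $F$. Constants $c$ are absolute.

\subsection{Preliminaries}

Put $w_{ij}=\max(\jp{v_i},\jp{v_j})$, and
\[
\av{A}=\frac1{N^2}\sum_{i<j}A_{ij}.
\]
We drop the indices $ij$ when they are clear. The components $X^1,X^2,X^3$ of $X_{ij}$ generate the rotations of $z_{ij}$, at twice the unit speed, with $v_i+v_j$ and the other velocities fixed. They are Killing fields of $S$, and $Xr=0$. We call their orbits \emph{collision spheres}. The measure $\sigma$ disintegrates into the uniform measures on these spheres. The part of $\nabla\psi$ tangent to a collision sphere has squared length $|X\psi|^2/(2r^2)$.

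\begin{lemma}[Coercivity]\label{alg}
Let $(v,\xi)\in L^4$ be a random element of $\R^3\times\R^3$ with $\E\xi=0$, and let $(v',\xi')$ be an independent copy. Let $\Gamma=\E[v\otimes\xi]$, and let $\lambda$ be the sum of the two smallest eigenvalues of the covariance $\Sigma$ of $v$. Then
\[
\E|(v-v')\times(\xi-\xi')|^2\ge2\lambda\,\E|\xi|^2+2|\Gamma|^2-2(\tr\Gamma)^2 .
\]
\end{lemma}

\begin{proof}
We may assume $\E v=0$. The vectors $v\times\xi+v'\times\xi'$ and $v\times\xi'+v'\times\xi$ are orthogonal in $L^2$, since each cross term contains an independent centered factor. So the left-hand side is at least
\[
2\E|v\times\xi'|^2+2\E\big[(v\times\xi')\cdot(v'\times\xi)\big].
\]
The first expectation is $\E[\xi\cdot(\tr\Sigma\operatorname{Id}-\Sigma)\xi]\ge\lambda\E|\xi|^2$. The second is $\E[(v\cdot v')(\xi\cdot\xi')-(v\cdot\xi)(v'\cdot\xi')]=|\Gamma|^2-(\tr\Gamma)^2$.
\end{proof}

Let $\xi=(\xi_i)$ be tangent to $S$ at $V$, so that $\sum\xi_i=0$ and $\sum v_i\cdot\xi_i=0$. Applying the lemma to $(v_i,\xi_i)$ with a uniformly chosen index gives
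\begin{equation}\label{coer}
\av{|z_{ij}\times(\xi_i-\xi_j)|^2}\ge\lambda(\mu_V)\,|\xi|^2/N .
\end{equation}
In particular, $L_N$ is elliptic on the open set of non-collinear configurations. By parabolic regularity, $F$ is smooth there for $t>0$, whatever $F(0)$ is. We may assume $F>0$ there. Otherwise we replace $F$ by $(1-s)F+s$, and let $s\to0$ in the final bounds of Corollary \ref{bounds}, using Fatou's lemma.

Fix a smooth function $\Theta:[0,\infty]\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$, and set
\[
\chi(V)=\Theta\big(M_6(\mu_V)/R\big)\,\Theta\big(\delta/\det\Sigma(\mu_V)\big).
\]
On $\cG$, $\chi=1$ and its derivatives vanish. On the support of $\chi$ we have $M_6\le2R$, $\lambda\ge c\delta$ and $w^6\le2RN$. Together with \eqref{Xphi}, this gives
\begin{equation}\label{chi}
|\nabla\chi|\le C,\qquad|X\chi|+|XX\chi|\le\frac{Cr^2w^4}N\le C,\qquad\av{w^9}\le CN^{1/2}\ \text{ on }\operatorname{supp}\chi .
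\end{equation}
We define
\begin{gather*}
h=\log F,\qquad u_{ij}=X_{ij}h,\qquad y=\frac{|\nabla h|^2}N,\qquad k=\av{\alpha r^{-2}|u|^4},\\
Y(t)=\int\chi^8Fy,\qquad K(t)=\int\chi^8Fk .
\end{gather*}
By \eqref{coer}, the Cauchy--Schwarz inequality and \eqref{alpha}, we have $\lambda^2y^2\le k\av{r^2(1+r)^3}$. Since $M_5\le M_6^{3/4}M_2^{1/4}$ and $M_2\le8$,
\begin{equation}\label{yk}
y^2\le C_\delta R^{3/4}k\ \text{ on }\operatorname{supp}\chi,\qquad\text{hence}\qquad Y^2\le C_\delta R^{3/4}K,
\end{equation}
where $C_\delta$ depends only on $\delta$.

Next we control close pairs. For $\eta>0$ let
\[
\cE_N=\frac1{N^2}\sum_{i\ne j}\frac{\jp{v_i}^4}{r_{ij}},\qquad\cE_N^\eta=\frac1{N^2}\sum_{i\ne j}\frac{\jp{v_i}^4}{r_{ij}}\mathbf 1_{r_{ij}\le\eta}.
\]

\begin{lemma}[Close Pairs]\label{hardy}
We have
\[
\int\chi^4F\cE_N\le C(1+Y)^{1/2},\qquad\int\chi^8F\cE_N^\eta\le C\eta^{1/2}(1+Y)^{3/4}.
\]
\end{lemma}

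\begin{proof}
Let $p(r)=1$ or $p(r)=\eta/(\eta+r)$, and let $e(z)=p(|z|)z/|z|$. Then $\dv e\ge p/r$ and $|(z\cdot\nabla)e|\le p$. Define a field $W$ on $\R^{3N}$ and numbers $B_j$, $B$ by
\[
W_j=\frac1N\sum_{i\ne j}\jp{v_i}^4e(v_j-v_i),\qquad B_j=\frac1N\sum_{i\ne j}\jp{v_i}^4p(r_{ij}),\qquad B^2=\frac1N\sum_jB_j^2 .
\]
Then $|W|\le\sqrt NB$ and $\dv W\ge N\cE_p$, where $\cE_p=N^{-2}\sum_{i\ne j}\jp{v_i}^4p(r_{ij})/r_{ij}$. The tangential part $W^\top$ is bounded and lies in $W^{1,1}(S)$, and
\[
\dv_SW^\top=\dv W-\sum_\nu\nu\cdot(DW)\nu-\frac{3N-4}{3N\theta}\sum_jW_j\cdot(v_j-\bar v).
\]
Here $\nu$ runs over the four unit normals of $S$: three common translations, and the dilation about $\bar v$. The derivative of $W_j$ along a common translation of all velocities, or along $(v_i-\bar v)_i$, is $O(B_j)$. Hence the sum over $\nu$ is $O(B)$. The last term is $O(NB)$. Integrating by parts against $\chi^sF$, with $s=4$ or $s=8$, we obtain
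\begin{equation}\label{hardy1}
\int\chi^sF\cE_p\le C\int\chi^{s-1}FB\,(\chi y^{1/2}+1).
\end{equation}
For $p=1$ we have $B\le M_4\le2R$, and $s=4$ gives the first bound. For $p=\eta/(\eta+r)$ we have $\cE_N^\eta\le2\cE_p$ and $p^2\le\eta/r$, so $B^2\le M_4\eta\cE_N$. With $s=8$, the right-hand side of \eqref{hardy1} is at most $C(\eta\int\chi^6F\cE_N)^{1/2}(1+Y)^{1/2}$. This gives the second bound.
\end{proof}

We use the inequality of Guillen--Silvestre \cite{GS}: every smooth positive even function $G$ on $\mathbb S^2$ satisfies
\[
\int_{\mathbb S^2}G\big(|\nabla^2\log G|^2+|\nabla\log G|^2\big)\ge\frac{19}4\int_{\mathbb S^2}G|\nabla\log G|^2 .
\]
On a collision sphere it reads
\begin{equation}\label{GSineq}
\int G|XX\log G|^2\ge19\int G|X\log G|^2 .
\end{equation}

\begin{lemma}[Localized Inequalities on Collision Spheres]\label{sphere}
Let $\mathrm{rem}=\chi^4F\,(|X\chi|^2+|X\chi|^4+|XX\chi|^2)$. There is an absolute constant $C_0$ such that, on every collision sphere,
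\begin{align*}
16\int\chi^8F|u|^2&\le\int\chi^8F|XXh|^2+C_0\int\mathrm{rem},\\
\int\chi^8F|u|^4&\le C_0\int\chi^8F|XXh|^2+C_0\int\mathrm{rem}.
\end{align*}
\end{lemma}

\begin{proof}
The antipodal map exchanges $v_i$ and $v_j$, so $G=\chi^8F$ is even. Apply \eqref{GSineq} to $G+s$ and let $s\to0$. Dominated convergence applies, since $|XXG|^2/G$ and $|XG|^4/G^3$ are bounded. So \eqref{GSineq} holds for $G$, with the integrals taken over $\{\chi>0\}$. On this set $\log G=h+8\log\chi$, and $G(|X\log\chi|^2+|XX\log\chi|^2)\le2\,\mathrm{rem}$. As $16<19$, Young's inequality gives the first bound.

For the second, integrate by parts:
\[
\int\chi^8F|u|^4=\int\chi^8|u|^2u\cdot XF\le4\int\chi^8F|u|^2|XXh|+8\int\chi^7F|u|^3|X\chi| .
\]
Young's inequality completes the proof.
\end{proof}

\subsection{Localized Dissipation Estimate}

Let $q(t)=\PP(V_t\notin\cG)$.

\begin{prop}\label{diss}
For $t>0$, we have $Y'(t)+cK(t)\le C\big(q(t)+N^{-1}\big)$.
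\end{prop}

\begin{proof}
Write $\Psi(F)=|\nabla F|^2/F$. Its first and second variations satisfy
\[
D\Psi[\alpha\psi]=\alpha D\Psi[\psi]+2\psi\,\nabla\alpha\cdot\nabla h,\qquad D^2\Psi[\psi,\psi]=2F|\nabla(\psi/F)|^2 .
\]
The map $\Psi$ commutes with isometries of $S$. Differentiating twice along the flow of a Killing field $Z$ gives $Z^2\Psi=D\Psi[Z^2F]+2F|\nabla Zh|^2$. Therefore
\[
D\Psi[\alpha Z^2F]=\alpha Z^2\Psi-2\alpha F|\nabla Zh|^2+2(\nabla\alpha\cdot\nabla h)Z^2F .
\]
We take for $Z$ the components of $X_{ij}$, multiply by $\chi^8$, and integrate the first and last terms by parts once. Since $Z\alpha=0$, we have $Z(\nabla\alpha\cdot\nabla h)=\nabla\alpha\cdot\nabla Zh$. Also $Z\Psi=F(Zh\,|\nabla h|^2+2\nabla h\cdot\nabla Zh)$. With summation over $l=1,2,3$, we find $Y'=T_0+T_1+T_2$, where
\begin{align*}
T_0&=-2\int\chi^8F\av{\alpha|\nabla u|^2+u^l\,\nabla\alpha\cdot\nabla u^l},\\
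T_1&=-\int F|\nabla h|^2\av{\alpha\,u\cdot X(\chi^8)},\\
T_2&=-2\int F\av{X^l(\chi^8)\,\nabla h\cdot(\alpha\nabla u^l+u^l\nabla\alpha)}.
\end{align*}
Set
\[
\mathcal D=\int\chi^8F\av{\alpha\big(|\nabla u|^2+r^{-2}|u|^2+r^{-2}|u|^4\big)}\ge K,\qquad
\mathcal R=\int\av{\alpha r^{-2}\,\mathrm{rem}}.
\]

\textbf{The main term.} The vector $\nabla\alpha$ is orthogonal to the collision sphere, and $|\nabla\alpha|\le3\sqrt2\,\alpha/r$ by \eqref{alpha}. Let $\partial_n$ be the derivative in its direction. Then $|\nabla u|^2\ge|XXh|^2/(2r^2)+|\partial_nu|^2$, and
\[
2|u^l\,\nabla\alpha\cdot\nabla u^l|\le\tfrac32\alpha|\partial_nu|^2+12\alpha r^{-2}|u|^2 .
\]
Hence
\[
T_0\le-\int\chi^8F\av{\tfrac12\alpha|\nabla u|^2+\tfrac34\alpha r^{-2}\big(|XXh|^2-16|u|^2\big)}.
\]
The weight $\alpha r^{-2}$ is constant on collision spheres. By Lemma \ref{sphere}, the second term contributes at most $C\mathcal R$. By the same lemma, $\mathcal D$ is at most an absolute multiple of $\int\chi^8F\av{\alpha|\nabla u|^2}+\mathcal R$. Thus
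\[
T_0\le-c\mathcal D+C\mathcal R .
\]
By \eqref{chi}, the bound $w^4\le CN^{2/3}$, Lemma \ref{hardy} and \eqref{yk},
\[
\mathcal R\le\frac C{N^2}\int\chi^4F\av{w^8/r}\le CN^{-4/3}\int\chi^4F\cE_N\le CN^{-4/3}(1+\mathcal D^{1/4}).
\]

\textbf{The cubic term.} By H\"older's inequality, on the support of $\chi$,
\[
\av{\alpha r^2w^4|u|}\le k^{1/4}\av{\alpha r^{10/3}w^{16/3}}^{3/4}\le Ck^{1/4},
\]
because $\alpha r^{10/3}w^{16/3}\le2w^6$. We have $|\nabla h|^2=Ny\le CNk^{1/2}$, and the factor $N$ cancels against \eqref{chi}. Since $X\chi=0$ on $\cG$,
\[
|T_1|\le C\int_{S\setminus\cG}\chi^7Fk^{3/4}\le C\mathcal D^{3/4}q^{1/4}.
\]

\textbf{The remaining term.} By \eqref{chi} and the Cauchy--Schwarz inequality,
\begin{align*}
|T_2|&\le CN^{-1/2}\int\chi^7Fy^{1/2}\av{\alpha r^2w^4(|\nabla u|+|u|/r)}\\
&\le CN^{-1/2}\mathcal D^{1/2}\Big(\int\chi^6Fy\av{rw^8}\Big)^{1/2}\le CN^{-1/4}\mathcal D^{3/4}.
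\end{align*}
In the last step we used $\av{rw^8}\le CN^{1/2}$ and $\int\chi^6Fy\le CK^{1/2}$.

Young's inequality absorbs $\mathcal R$, $T_1$ and $T_2$ into $-c\mathcal D$, at the cost of $C(q+N^{-1})$.
\end{proof}

\begin{cor}\label{bounds}
For all $t>0$,
\begin{equation}\label{Ybound}
Y(t)\le\frac{C_\delta R^{3/4}}t+C\int_0^t\big(q(s)+N^{-1}\big)\ud s,
\end{equation}
with $C_\delta$ depending only on $\delta$. For $t\le T$, with $C_T=C(R,\delta,T)$,
\begin{equation}\label{Kbound}
\int_0^ts^{3/2}K(s)\ud s\le C_T\sqrt t,\qquad\int_0^T\!\!\int\chi^8F\cE_N^\eta\ud s\le C_T\sqrt\eta .
\end{equation}
\end{cor}

\begin{proof}
Let $\tilde Y(t)=Y(t)-C\int_0^t(q+N^{-1})$. By Proposition \ref{diss} and \eqref{yk}, $\tilde Y'\le-\tilde Y_+^2/(C_\delta R^{3/4})$ on $(0,\infty)$, after enlarging $C_\delta$. This gives \eqref{Ybound}, with no information on $\tilde Y$ at $t=0$. Integrating Proposition \ref{diss} gives $\int_s^{2s}K\le C_T/s$ for $s\le T$. Summing over dyadic $s$ gives the first bound in \eqref{Kbound}. The second follows from Lemma \ref{hardy}, since $s^{-3/4}$ is integrable at $0$.
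\end{proof}

Theorem \ref{gen} follows from \eqref{Ybound} for $t\le1$. For $t>1$, we start the equation at time $t-1$.

\section{Uniqueness from a Weak Initial Trace}\label{sec3}

For a probability measure $g$ on $\R^3$ and $\psi\in C_c^\infty(\{v\ne v_*\};\R^3)$, let
\[
\Lambda_\psi(g)=\iint\big(-4X\cdot\psi-3r^{5/3}|\psi|^{4/3}\big)\ud g\ud g_*,\qquad\cK(g)=\sup_\psi\Lambda_\psi(g).
\]
This is the dual form of the quartic dissipation. Indeed, $4U\cdot\psi-3r^{5/3}|\psi|^{4/3}\le r^{-5}|U|^4$ for all $U\in\R^3$, with equality for a suitable $\psi$.

\begin{thm}\label{unique}
Let $g$ be a weak solution on $[0,\tau]$ with $g_0=f_0$, $M_6(g_t)\le R$ and $\det\Sigma(g_t)\ge\delta$. Assume that
\begin{equation}\label{hyp}
\int_0^\tau s^{3/2}\cK(g_s)\ud s<\infty,\qquad\liminf_{t\to0}\frac1{\sqrt t}\int_0^ts^{3/2}\cK(g_s)\ud s<\infty .
\end{equation}
Then $g=f$ on $[0,\tau]$.
\end{thm}

No entropy bound at $t=0$ is assumed. In this section constants may depend on $g$ and $f$.

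\subsection{Consequences of the Quartic Bound}

When $I(g)<\infty$ we write
\[
U=z\times(\nabla\log g-\nabla\log g_*),\qquad D(g)=\frac12\iint r^{-3}|U|^2gg_* .
\]

\begin{lemma}\label{KI}
Let $g$ be a measure without atoms, with $M_6(g)\le R$, $\det\Sigma(g)\ge\delta$ and $\cK(g)<\infty$. Then $I(g)<\infty$ and $\iint r^{-5}|U|^4gg_*\le\cK(g)$. For every $L\ge1$,
\begin{equation}\label{IK}
I(g)\le C\big(1+\cK(g)^{1/2}\big),\qquad I(g)\le C\big(1+L^3D(g)+L^{-1/2}\cK(g)^{1/2}\big),
\end{equation}
with $C=C(R,\delta)$.
\end{lemma}

\begin{proof}
Let $G=g\otimes g$. By duality, there is a field $U$ with $XG=UG$ off the diagonal and $\iint r^{-5}|U|^4\ud G\le\cK(g)$. By the Cauchy--Schwarz inequality, $\iint|U|^2\ud G\le C\cK(g)^{1/2}$. The diagonal is $G$-null, and $X$ annihilates functions of $r$. Hence $XG=UG$ on all of $\R^6$.

Let $\tilde g$ be the convolution of $g$ with an isotropic Gaussian. Since $X$ generates rotations of $\R^6$, it commutes with this convolution. By Jensen's inequality,
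\[
\iint|X\log(\tilde g\tilde g_*)|^2\,\tilde g\tilde g_*\le\iint|U|^2\ud G .
\]
Apply Lemma \ref{alg} with $v\sim\tilde g$ and $\xi=\nabla\log\tilde g(v)$, so that $\Gamma=-\operatorname{Id}$. It gives $2\lambda(g)I(\tilde g)\le12+\iint|U|^2\ud G$. Letting the variance tend to $0$, we get the same bound for $I(g)$. This identifies $U$ and proves the first inequality in \eqref{IK}. For the second, split the integral at $r=L$ and use $\iint_{r>L}r^5\ud G\le C/L$.
\end{proof}

From now on $g$ is the solution in Theorem \ref{unique}. Since $\cE(g_t)<\infty$ excludes atoms, Lemma \ref{KI} applies for almost every $t$. In particular, $I(g_t)\in L^2_{\rm loc}((0,\tau])$. For $\kappa>0$ let
\[
h_\kappa(s)=\big(s\log(s/\kappa)-s+\kappa\big)\mathbf 1_{s>\kappa},\qquad H_\kappa(g)=\int h_\kappa(g).
\]
We use the mollifier $\zeta_\ell(v)=c\,\ell^{-3}e^{-\jp{v/\ell}}$, of integral $1$, and write $g^\ell=g*\zeta_\ell$.

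\begin{lemma}[Entropy Identities]\label{chain}
Let $0<s<t\le\tau$ and $H(g_s)<\infty$. Then $H(g_t)+\int_s^tD=H(g_s)$. If $\kappa'=8\pi\kappa^2$ and $\kappa>0$ on $[s,t]$, then
\[
H_{\kappa(t)}(g_t)\le H_{\kappa(s)}(g_s).
\]
\end{lemma}

\begin{proof}
Hardy's inequality gives $\sup_x\int g|v-x|^{-2}\ud v\le I(g)$. Hence $|a*g|\le CI^{1/2}$ and $|b*g|\le2I$. So $\partial_tg=\nabla\cdot J$, where $J=(a*g)\nabla g-(b*g)g$ satisfies $\int|J|^2/g\le CI^2$. This is integrable on $[s,t]$.

For $\beta(x)=x\log x$ or $\beta=h_\kappa$, the mollified equation gives
\[
\frac{\ud}{\ud t}\int\beta(g^\ell)=-\int\beta''(g^\ell)\nabla g^\ell\cdot J^\ell .
\]
As $\ell\to0$, the fields $J^\ell/\sqrt{g^\ell}$ and $\nabla g^\ell/\sqrt{g^\ell}$ converge almost everywhere on $\{g>0\}$. By Jensen's inequality, their $L^2$ norms on $[s,t]\times\R^3$ do not exceed those of their limits. So they converge in $L^2$. Moreover $0\le x\beta''(x)\le1$, and $\nabla g=0$ almost everywhere on $\{g=\kappa\}$. We may therefore pass to the limit, also when $\kappa$ depends on time. The endpoint values converge by Jensen's inequality and lower semicontinuity.

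For $\beta=x\log x$, symmetrization gives $\int J\cdot\nabla\log g=D$. For $\beta=h_\kappa$, put $m=(g-\kappa)_+$. Since $a\ge0$ is even and $\nabla\cdot b=-8\pi\delta_0$,
\[
\int\frac{(a*g)\nabla m\cdot\nabla m}{g}\ge\iint a(z)\nabla m\cdot\nabla m_*=8\pi\int m^2,\qquad\int(b*g)\cdot\nabla m=8\pi\int gm .
\]
As $\partial_\kappa h_\kappa(g)=-m/\kappa$, we obtain
\[
\frac{\ud}{\ud t}H_{\kappa(t)}(g_t)\le8\pi\int(g-m)m-\frac{\kappa'}\kappa\int m=\Big(8\pi\kappa-\frac{\kappa'}\kappa\Big)\int m=0.\qedhere
\]
\end{proof}

We also need a bound on the motion of mass at scale $\ell$. Let
\[
P_\ell(t)=\sup_x\int\frac{\ud g_t(v)}{(\ell^2+|v-x|^2)^{1/2}} .
\]

\begin{lemma}\label{move}
Let $\varphi\in C_b^2$ satisfy $|\nabla\varphi|+\ell|\nabla^2\varphi|\le C\phi$, where $\phi(v)\le C\phi(v_*)$ whenever $r\le\ell$. For almost every $t$,
\[
\Big|\iint\cA\varphi\,g_tg_{t*}\Big|\le C\min\Big\{\cK^{1/4}\Big(P_\ell\int\phi^{4/3}g_t\Big)^{3/4},\ D^{1/2}\Big(P_\ell\int\phi^2g_t\Big)^{1/2}\Big\}.
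\]
\end{lemma}

\begin{proof}
Integrate by parts along $X$, using cutoffs that depend only on $r$ and $|v|^2+|v_*|^2$. The left-hand side is then at most $\frac12\iint r^{-2}|U|\,|\nabla\varphi-\nabla\varphi_*|\,gg_*$. We have $|\nabla\varphi-\nabla\varphi_*|\le C(\phi+\phi_*)\min(1,r/\ell)$. Apply H\"older's inequality with $r^{-5/4}|U|\in L^4(gg_*)$, or with $r^{-3/2}|U|\in L^2(gg_*)$. Then use $r^{-1}\min(1,r/\ell)\le C(\ell^2+r^2)^{-1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{unique}}

Let $\kappa_0=\sup_{t\le\tau}\|f_t\|_{L^\infty}$. In Steps 1--3, $t$ runs along a sequence tending to $0$ on which the quotient in \eqref{hyp} is bounded. By H\"older's inequality and \eqref{IK},
\begin{equation}\label{seq}
\int_0^t\cK^{1/4}\ud s\le C\sqrt t,\qquad\int_{t/2}^t\cK\ud s\le\frac Ct,\qquad\int_{t/2}^tI\ud s\le C .
\end{equation}

\textbf{Step 1: the potential is bounded at scale $\sqrt t$.} Let $\ell=t^{1/4}$. Apply Lemma \ref{move} to $\varphi=(\ell^2+|v-x|^2)^{-1/2}$ and $\phi=\varphi^2$. Since $\int\varphi^{8/3}g\le\ell^{-5/3}P_\ell$, for $s\le t$ we get
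\[
P_\ell(s)\le P_\ell(0)+C\ell^{-5/4}\int_0^s\cK^{1/4}P_\ell^{3/2}.
\]
Here $P_\ell(0)\le C$, because $f_0\in L^1\cap L^\infty$, and $\ell^{-5/4}\int_0^t\cK^{1/4}\le Ct^{3/16}\to0$. Hence $P_\ell\le C$ on $[0,t]$ for small $t$.

Next take $\varphi=e^{-\jp{(v-x)/\ell}}$ and $\phi=\varphi/\ell$. The local mass $n(s)=\int\varphi\ud g_s$ satisfies $n(0)\le C\ell^3$ and $|n'|\le C\ell^{-1}\cK^{1/4}n^{3/4}$. Therefore
\[
n(s)\le C(\ell^3+t^2\ell^{-4})\le Ct^{3/4}\qquad\text{for }s\le t .
\]
So every ball of radius $\ell$ has mass at most $Ct^{3/4}$. Splitting the potential at $|v-x|=\ell$ gives
\begin{equation}\label{Pbound}
P_{\sqrt t}(s)\le CP_\ell(s)+Ct^{3/4}t^{-1/2}\le C\qquad\text{for }s\le t .
\end{equation}

\textbf{Step 2: an estimate for the truncated entropy.} Now let $\ell=\sqrt t$. By \eqref{weak}, $\|\partial_sg^\ell_s\|_{L^1}\le C\ell^{-2}\cE(g_s)$. So $s\mapsto H_{\kappa_0}(g_s^\ell)$ is absolutely continuous on $[0,t]$, with derivative
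\[
\iint\cA\varphi_s\,g_sg_{s*},\qquad\varphi_s=\zeta_\ell*\log_+(g_s^\ell/\kappa_0).
\]
It vanishes at $s=0$, because $f_0\le\kappa_0$. Since $|\nabla\zeta_\ell|\le\zeta_\ell/\ell$, the function $\log_+(g^\ell_s/\kappa_0)$ is $\ell^{-1}$-Lipschitz. Thus Lemma \ref{move} applies to $\varphi_s$ with $\phi=1/\ell$. With \eqref{Pbound}, we obtain for $s\le t$
\[
H_{\kappa_0}(g_s^\ell)\le\frac C{\sqrt t}\min\Big\{\int_0^t\cK^{1/4},\int_0^tD^{1/2}\Big\}.
\]
The function $x\log x-h_{\kappa_0}(x)$ is convex. Jensen's inequality and the HWI inequality \cite{OV} give
\[
H_{\kappa_0}(g_s)-H_{\kappa_0}(g_s^\ell)\le H(g_s)-H(g_s^\ell)\le W_2(g_s,g_s^\ell)I(g_s)^{1/2}\le C\ell I(g_s)^{1/2}.
\]
Choose $s_t\in(t/2,t)$ at which $I$ does not exceed its average over this interval. Then
\begin{equation}\label{Hk}
H_{\kappa_0}(g_{s_t})\le\frac C{\sqrt t}\min\Big\{\int_0^t\cK^{1/4},\int_0^tD^{1/2}\Big\}+C\Big(\int_{t/2}^tI\Big)^{1/2}.
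\end{equation}

\textbf{Step 3: the truncated entropy tends to zero.} By \eqref{seq} and \eqref{Hk}, $H_{\kappa_0}(g_{s_t})\le C$, and hence $H(g_{s_t})\le C$. The moment bound gives a lower bound for $H(g_\tau)$. So Lemma \ref{chain} yields $\int_0^\tau D<\infty$. Consequently,
\[
\frac1{\sqrt t}\int_0^tD^{1/2}\le\Big(\int_0^tD\Big)^{1/2}\to0 .
\]
By the second inequality in \eqref{IK} and by \eqref{seq},
\[
\int_{t/2}^tI\le C\Big(t+L^3\int_0^tD+L^{-1/2}\Big).
\]
Letting $t\to0$ and then $L\to\infty$ shows that the left-hand side tends to $0$. Using \eqref{Hk} again, we get $H_{\kappa_0}(g_{s_t})\to0$.

\textbf{Step 4: conclusion.} Let $\kappa(s)=\kappa_0/(1-8\pi\kappa_0s)$ and $t_1=\min\{\tau,(16\pi\kappa_0)^{-1}\}$. For $0<s\le t_1$ and small $t$, Lemma \ref{chain} gives
\[
H_{\kappa(s)}(g_s)\le H_{\kappa(s_t)}(g_{s_t})\le H_{\kappa_0}(g_{s_t})\to0 .
\]
Thus $g\le2\kappa_0$ on $[0,t_1]$, and $g=f$ there by Proposition \ref{known}. Now $H_{\kappa_0}(g_{t_1})=0$, so Lemma \ref{chain} applies directly from time $t_1$. It gives $g=f$ on a second interval of the same length. After finitely many steps we reach $\tau$. \qed

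\section{Mean-field Limit on Bounded Time Intervals}\label{sec4}

In this section and in Subsections \ref{sub51} and \ref{sub52}, we assume that $\eps_N>0$, and that $V_0$ is a uniformly random permutation of a deterministic configuration with
\begin{equation}\label{det}
\mu^N_0\to f_0\ \text{ weakly},\qquad M_6(\mu^N_0)\le R_0 .
\end{equation}
The permutation makes $F_N$ exchangeable and does not change the law of $(\mu_t^N)_{t\ge0}$. The sphere $S$ is admissible for large $N$, since $\bar v\to0$ and $\theta\to1$. Fix $T>0$ and set
\begin{equation}\label{Rdelta}
R=R_0+1+\sup_{t\le T}M_6(f_t),\qquad\delta=\tfrac12\min\big\{1,(2\pi e)^{-3}\|f_0\|_{L^\infty}^{-2}\big\}.
\end{equation}
Let $\tau_N$ be the first time at which $M_6(\mu_t^N)\ge R$ or $\det\Sigma(\mu_t^N)\le\delta$, and $\tau_N=T$ if this does not happen before $T$. For large $N$, we have $V_t\in\cG$ on $[0,\tau_N]$.

\begin{prop}\label{finite}
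We have $\PP(\tau_N<T)\to0$, and $\sup_{t\le T}W_2(\mu^N_t,f_t)\to0$ in probability.
\end{prop}

\begin{proof}
\textbf{Step 1: tightness and the limit equation.} Let $\varphi\in C^2$ with $|\nabla^2\varphi|\le C\jp v^4$. By It\^o's formula, for $t\le\tau_N$,
\begin{equation}\label{ito}
\int\varphi\ud\mu^N_t=\int\varphi\ud\mu^N_0+\int_0^t\av{\alpha\,X\cdot X\big(\varphi(v_i)+\varphi(v_j)\big)}\ud s+\mathfrak m_t^N .
\end{equation}
By \eqref{Xphi} and \eqref{chi}, the quadratic variation of the martingale $\mathfrak m^N$ grows at rate at most $CN^{-1}\av{w^9}\le CN^{-1/2}$. So $\sup_{t\le\tau_N}|\mathfrak m_t^N|\to0$ in $L^2$.

Split the drift by means of $\Theta(r/\eta)$. Once $\eps_N<\eta$, the far part is
\[
\iint\big(1-\Theta(r/\eta)\big)\cA\varphi\ud\mu_s^N\ud\mu^N_{s*}.
\]
The kernel is continuous with growth of order $4$. So this is a bounded continuous function of $\mu_s^N$ on the $W_2$-compact set $\mathcal P=\{M_6\le R\}$. The near part is at most $C\cE_N^{2\eta}$, and by \eqref{Kbound}
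\begin{equation}\label{near}
\E\int_0^{\tau_N}\cE^{2\eta}_N(V_s)\ud s\le C\sqrt\eta .
\end{equation}
Hence $(\mu^N_{\cdot\wedge\tau_N},\tau_N)$ is tight in $C([0,T];\mathcal P)\times[0,T]$. Let $(g,\tau)$ be a limit in law along a subsequence. Then $g_0=f_0$, $M_6(g_t)\le R$ and $\det\Sigma(g_t)\ge\delta$.

Approximate $\jp v^4r^{-1}\mathbf 1_{r<2\eta}$ from below by bounded continuous kernels. For each of them the diagonal $i=j$ contributes $O(1/N)$. So \eqref{near} passes to the limit:
\[
\E\int_0^\tau\!\iint_{r<2\eta}\frac{\jp v^4}{r}\ud g_s\ud g_{s*}\ud s\le C\sqrt\eta .
\]
Let $N\to\infty$ and then $\eta\to0$ in \eqref{ito}, for a countable dense family of test functions. We find that $g$ is almost surely a weak solution on $[0,\tau]$.

\textbf{Step 2: the quartic bound.} Choose a sequence $(\psi_l)$, with $\psi_1=0$, such that $\cK=\sup_l\Lambda_{\psi_l}$. Write $\Lambda_l=\Lambda_{\psi_l}$ and $\cK_n=\max_{l\le n}\Lambda_l\ge0$. Fix $n$ and set
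\[
\pi_l(V)=\frac{e^{n\Lambda_l(\mu_V)}}{\sum_{m\le n}e^{n\Lambda_m(\mu_V)}},\qquad\text{so that}\qquad\sum_{l\le n}\pi_l\Lambda_l\ge\cK_n-\frac{\log n}n .
\]
When $(v_i,v_j)$ lies in the support of $\psi_l$, we have $|X_{ij}(\chi^8\pi_l)|\le C_n/N$, and $\alpha=r^{-3}$ for large $N$. Integrating by parts on $S$, at any time $s>0$,
\begin{align*}
\int\chi^8\pi_lF_N\Lambda_l(\mu_V)&\le\frac1{N^2}\sum_{i\ne j}\int\chi^8\pi_lF_N\big(4u_{ij}\cdot\psi_l-3r_{ij}^{5/3}|\psi_l|^{4/3}\big)+\frac{C_n}N\\
&\le2\int\chi^8\pi_lF_Nk+\frac{C_n}N,
\end{align*}
where $\psi_l$ is evaluated at $(v_i,v_j)$. Summing over $l$, and using $\chi(V_s)=1$ for $s\le\tau_N$,
\[
\E\big[\mathbf 1_{s\le\tau_N}\cK_n(\mu_s^N)\big]\le2K(s)+\frac{C_n}N+\frac{\log n}n .
\]
Multiply by $s^{3/2}$, integrate, and use \eqref{Kbound}. Letting $N\to\infty$ and then $n\to\infty$, we obtain
\[
\E\int_0^{t\wedge\tau}s^{3/2}\cK(g_s)\ud s\le C\sqrt t\qquad\text{for }t\le T .
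\]
By Fatou's lemma, \eqref{hyp} holds almost surely on $\{\tau>0\}$. Theorem \ref{unique} gives $g=f$ on $[0,\tau]$. Since the subsequence was arbitrary,
\begin{equation}\label{stopped}
\sup_{t\le\tau_N}W_2(\mu_t^N,f_t)\to0\quad\text{in probability}.
\end{equation}

\textbf{Step 3: removal of the stopping time.} By \eqref{stopped}, Proposition \ref{known} and \eqref{Rdelta}, $\det\Sigma(\mu^N_{\tau_N})>\delta$ with probability tending to $1$. Apply \eqref{ito} and \eqref{weak} to $\varphi=\jp v^6$. The far parts converge by \eqref{stopped}. The near parts are small by \eqref{near} and because $\int_0^T\cE(f_s)\ud s<\infty$. Therefore
\[
M_6(\mu^N_{\tau_N})-M_6(\mu_0^N)-\big(M_6(f_{\tau_N})-M_6(f_0)\big)\to0\quad\text{in probability}.
\]
By \eqref{Rdelta}, $M_6(\mu^N_{\tau_N})<R$ with probability tending to $1$. On $\{\tau_N<T\}$, one of these two strict inequalities fails. Hence $\PP(\tau_N<T)\to0$.
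\end{proof}

\section{Relaxation and Strong Chaos}\label{sec5}

Keep \eqref{det} and \eqref{Rdelta}, and let $G=\chi^8F_N(T)$. By Proposition \ref{finite}, $q\to0$ uniformly on $[0,T]$, and the mass $Z_N$ of $G$ tends to $1$. By \eqref{chi}, $\int|\nabla G|^2/G\le2NY(T)+C$. So \eqref{Ybound} gives
\begin{equation}\label{IG}
\limsup_{N\to\infty}\frac1N\int\frac{|\nabla G|^2}G\ud\sigma\le\frac{2C_\delta R^{3/4}}T .
\end{equation}

\subsection{Uniform-in-time Convergence}\label{sub51}

Let $T\ge1$. By Proposition \ref{known}, $R\le CT$ with $C=C(f_0,R_0)$, while $\delta$ does not depend on $T$. The right-hand side of \eqref{IG} is thus at most $CT^{-1/4}$.

The Ricci curvature of $S$ is $(3N-5)/(3N\theta)\ge\frac14$. Hence $\sigma$ satisfies the logarithmic Sobolev and Talagrand inequalities with absolute constants \cite{BE,OV}. For $t\ge T$, let $G_t=e^{(t-T)L_N}G/Z_N$. Relative entropy with respect to the invariant measure $\sigma$ does not increase, so
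\[
W_2^2(G_t\sigma,\sigma)\le C\int G_t\log G_t\ud\sigma\le C\int G_T\log G_T\ud\sigma\le\frac C{Z_N}\int\frac{|\nabla G|^2}G\ud\sigma .
\]
The measure $F_N(t)-Z_NG_t\sigma$ is nonnegative and has mass $1-Z_N$. Also $W_2^2(\mu_V,\mu_{V'})\le|V-V'|^2/N$, and $W_2(\mu_V,\cM)$ is bounded on $S$. Therefore
\[
\E W_2^2(\mu_t^N,\cM)\le\frac2NW_2^2(G_t\sigma,\sigma)+2\int W_2^2(\mu_V,\cM)\ud\sigma+C(1-Z_N).
\]
The middle term tends to $0$, because $\sigma$ is the law of a Gaussian sample after recentering and rescaling. We conclude that
\begin{equation}\label{long}
\limsup_{N\to\infty}\ \sup_{t\ge T}\ \E W_2^2(\mu^N_t,\cM)\le CT^{-1/4}.
\end{equation}
For a fixed $t\ge T$, Proposition \ref{finite} and \eqref{long} give $W_2^2(f_t,\cM)\le CT^{-1/4}$. Using Proposition \ref{finite} once more on $[0,T]$, we get
\[
\limsup_{N\to\infty}\ \sup_{t\ge0}\ \E W_2^2(\mu_t^N,f_t)\le CT^{-1/4}.
\]
Since $T$ is arbitrary, the left-hand side is $0$.

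\subsection{Convergence in Total Variation}\label{sub52}

Fix $T>0$ and $k\ge1$. Given $x=(v_1,\dots,v_k)$, the other velocities of a point of $S$ can be written as $v_j=m(x)+\rho(x)\omega_j$, where $\sum\omega_j=0$ and $\sum|\omega_j|^2=1$. Under $\sigma$, the vector $\omega$ is uniform on this sphere and independent of $x$. On bounded sets of $x$, the two constraints defining $S$ give $|\nabla m|\le C/N$ and $|\nabla\rho|\le C/\sqrt N$ for large $N$.

The $k$-marginal of $G\sigma$ is $G_k\sigma_k$, where $\sigma_k$ is the marginal of $\sigma$ and
\[
G_k(x)=\int G\big(x,m(x)+\rho(x)\omega\big)\ud\omega .
\]
Let $(\nabla G)_i$ be the $i$-th block of the tangential gradient. By the chain rule, on bounded sets,
\[
|\nabla_xG_k|\le\int\Big(\sum_{i\le k}|(\nabla G)_i|+CN^{-1/2}|\nabla G|\Big)\ud\omega .
\]
By exchangeability and \eqref{IG}, the integral of the right-hand side against $\sigma_k$ is bounded. The density of $\sigma_k$ converges locally uniformly to $\cM^{\otimes k}$. So $G_k$ is bounded in $W^{1,1}_{\rm loc}$, and $G_k\sigma_k$ is relatively compact in $L^1_{\rm loc}$.

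By Proposition \ref{finite} and exchangeability, $F_{N,k}(T)\to f_T^{\otimes k}$ weakly. The difference $F_{N,k}(T)-G_k\sigma_k$ is nonnegative and has mass $1-Z_N\to0$. Hence $G_k\sigma_k\to f_T^{\otimes k}$ in $L^1_{\rm loc}$, and then in $L^1$ because the masses converge. This proves $\|F_{N,k}(T)-f_T^{\otimes k}\|_{TV}\to0$.

\subsection{Proof of Theorems \ref{main} and \ref{relax}}

Both theorems are now proved under \eqref{det} when $\eps_N>0$. The proofs apply equally to any subsequence of values of $N$.

Suppose that $\eps_N=0$ for some or all $N$. Take any finite horizons $T_N\to\infty$, large enough that the supremum in time under consideration is attained up to $1/N$ on $[0,T_N]$. By Proposition \ref{nocoll}, there is $\eps_N'\in(0,1/N)$ such that the systems with parameters $0$ and $\eps_N'$ coincide on $[0,T_N]$ with probability at least $1-1/N$. All the errors are bounded on $S$, so the conclusions carry over. This proves Theorem \ref{relax}, and Theorem \ref{main} under \eqref{det}.

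For general data, let $e_N(V)$ be any of the quantities
\[
\E\Big[1\wedge\sup_{t\le T}W_2(\mu^N_t,f_t)\Big],\qquad\sup_{t\ge0}\E W_2^2(\mu^N_t,f_t),\qquad\|F_{N,k}(T)-f_T^{\otimes k}\|_{TV},
\]
computed for the system started from a random permutation of $V$. We have shown that $e_N\to0$ along every sequence of configurations satisfying \eqref{det}. By \eqref{data} and Markov's inequality, $e_N(V_0)\to0$ in probability. Conservation of energy gives $e_N(V)\le CM_2(\mu_V)$, and $M_2(\mu^N_0)$ is uniformly integrable by \eqref{data}. Hence $\E e_N(V_0)\to0$. By conditioning on $\mu_0^N$, each error in Theorem \ref{main} is at most the corresponding $\E e_N(V_0)$. \qed

\appendix

\section{Well-posedness of the Particle System}\label{app}

\begin{prop}\label{nocoll}
Let $N\ge4$, and let $V_0$ consist of distinct points which are not all on one line. Then \eqref{SDE} with $\eps=0$ has a unique global strong solution, and no two velocities ever coincide. For every $T$, this solution agrees on $[0,T]$ with the solution for the parameter $\eps$, with probability tending to $1$ as $\eps\to0$.
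\end{prop}

\begin{proof}
Let $T_\eps$ be the first time at which some $r_{ij}$ is at most $\eps$. By \eqref{alpha} and pathwise uniqueness, the singular system has a unique solution up to $T_*=\lim_{\eps\to0}T_\eps$, and it agrees with the regularized one up to $T_\eps$. It suffices to show that $T_*=\infty$ almost surely. Constants here depend on $N$, $T$ and the sphere $S$ through $V_0$.

First start the regularized system from $\sigma$. It is then stationary and reversible. For a smooth function $\psi$ on $S$, the forward--backward martingale decomposition of Lyons--Zheng \cite{LZ} and Doob's inequality give
\[
\E\sup_{t\le T}\psi(V_t)^2\le C\int\Big(\psi^2+\sum_{i<j}\alpha(r_{ij})|X_{ij}\psi|^2\Big)\ud\sigma .
\]
Take $\psi=\Theta(r_{12}/\eps)$. Since $X_{12}\psi=0$, the integrand is at most
\[
C\,\mathbf 1_{r_{12}\le2\eps}\Big(1+\eps^{-2}\sum_{j\ge3}\big(r_{1j}^{-1}+r_{2j}^{-1}\big)\Big).
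\]
For $N\ge4$, the pair $(z_{12},z_{1j})$ has a bounded, compactly supported density on $\R^6$ under $\sigma$, and so does $(z_{12},z_{2j})$. The integral is therefore $O(\eps)$. Summing over pairs, $\PP_\sigma(T_\eps\le T)\le C\eps$. Thus $T_*=\infty$ almost surely from $\sigma$-almost every starting point.

Now start from $V_0$. By \eqref{coer}, the singular generator is smooth and elliptic in a small ball around $V_0$ in $S$. The process killed on leaving this ball has an absolutely continuous law at each time $t>0$. By the Markov property, $\PP(T_*<\infty)$ is at most the probability of leaving the ball before time $t$. This tends to $0$ as $t\to0$.
\end{proof}

\end{document}
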